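\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CC}{\widehat{\mathbb{C}}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Leb}{Leb}

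\begin{document}

\title[Almost every TCE rational map is Collet-Eckmann]{Almost every topological Collet-Eckmann rational map is Collet-Eckmann}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Rational map, Collet-Eckmann condition, slow recurrence, topological invariance}

\begin{abstract}
For rational maps with several critical points, the Collet-Eckmann condition is stronger than its topological counterpart and is not preserved by topological conjugacy. We show that in every degree these defects are confined to a set of Lebesgue measure zero. Almost every non-hyperbolic topological Collet-Eckmann map is Collet-Eckmann and has the whole sphere as its Julia set. Its critical orbits are typical for the absolutely continuous invariant measure, and they approach the critical set polynomially, with exponent exactly $1/2$. This proves the conjecture that almost every Collet-Eckmann rational map is slowly recurrent, and answers a question of Bylund.
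\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Fix an integer $d\ge 2$, and let $\Rat_d$ be the space of rational maps of degree $d$ of the Riemann sphere $\CC$. For $f$ in $\Rat_d$ we write $J(f)$ for the Julia set, $\Crit(f)$ for the set of critical points, and $\Crit'(f):=\Crit(f)\cap J(f)$. The map $f$ is \emph{hyperbolic} if each critical orbit converges to an attracting cycle. Unless we say otherwise, distances and derivatives are spherical.

\begin{definition}
A rational map $f$ without parabolic cycles satisfies the \emph{Collet-Eckmann condition} (CE condition) if there are $C>0$ and $\mu>1$ such that
$$|Df^n(f(c))|\ge C\mu^n\qquad(n\ge1)$$
for every $c$ in $\Crit'(f)$ whose forward orbit contains no further critical point.
\end{definition}

The condition goes back to~\cite{CE83} for unimodal maps and to~\cite{Prz98} for rational maps. When there is only one critical point it is invariant under topological conjugacy~\cite{NP98,PRo99}. The reason is that it is then equivalent to the \emph{Topological Collet-Eckmann condition} (TCE condition), which we recall in Section~\ref{sec:prelim}. With several critical points CE still implies TCE~\cite{PRo98}, but the converse fails, and so does the invariance of CE~\cite{PRS03,Mih08}. Luzzatto and Wang~\cite{LW06} and Li~\cite{Li17} recovered the invariance by assuming that the critical orbits approach the critical set slowly. Li's theorem covers rational maps; see also Bylund~\cite{Byl22}.

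The scope of these results depends on how common slow recurrence is. It is typical in the real quadratic family by Avila and Moreira~\cite{AM05}, and among summable interval maps in transversal families by Gao and Shen~\cite{GS14}. For rational maps, the conjecture that almost every CE map is slowly recurrent is stated in~\cite{Asp24}; see also~\cite{ABC22}. Bylund~\cite{Byl22} raised the stronger question of whether almost every TCE map is slowly recurrent, which would make TCE and CE equivalent up to a null set. The density theorems of Aspenberg~\cite{Asp24} and of Aspenberg, Bylund and Cui~\cite{ABC22} take both CE and slow recurrence as hypotheses, so they leave these questions open.

In this paper we answer both questions affirmatively, in every degree, and we determine the statistics of the critical orbits of almost every TCE map.

\subsection{Statement of results}
``Almost every'' always refers to Lebesgue measure.

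\begin{definition}
A rational map $f$ satisfies the \emph{polynomial recurrence condition with exponent $\beta>0$} if there is $C>0$ such that
$$\dist(f^n(c),c')\ge Cn^{-\beta}$$
for all $c,c'$ in $\Crit'(f)$ and all $n\ge1$.
\end{definition}

\begin{theorem}\label{thm:main}
Almost every map in $\Rat_d$ that satisfies the TCE condition satisfies the CE condition, and the polynomial recurrence condition with every exponent $\beta>1/2$.
\end{theorem}

\begin{corollary}\label{cor:inv}
For almost every $f$ in $\Rat_d$ the following are equivalent: $f$ satisfies TCE; $f$ satisfies CE; some rational map topologically conjugate to $f$ satisfies CE; every rational map topologically conjugate to $f$ satisfies CE.
\end{corollary}

Non-hyperbolic CE maps have positive measure in $\Rat_d$~\cite{Asp13}, so these statements are not only about hyperbolic maps. They follow from two more precise theorems, which hold in other parameter spaces as well.

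\begin{definition}
Let $\Lambda$ be an irreducible, locally closed algebraic subvariety of $\Rat_d$, and let $k$ be the dimension of its image in the space of M\"obius conjugacy classes. We call $\Lambda$ a \emph{full family} if, outside a countable union of proper subvarieties, every map in $\Lambda$ has exactly $k$ non-periodic critical points, and the orbit of each of them is infinite and does not return to the critical set.
\end{definition}

Examples are $\Rat_d$, the polynomials of degree $d$, the family $z^d+c$, and the irreducible components of the spaces of rational maps with prescribed critical multiplicities. We use Lebesgue measure on the smooth part of $\Lambda$.

\begin{theorem}\label{thm:fatou}
In a full family, almost every map that satisfies the TCE condition and has non-empty Fatou set is hyperbolic. In particular, non-hyperbolic TCE polynomials have measure zero in every degree.
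\end{theorem}

This was known for the family $z^d+c$, see~\cite{ALS11,ABC24}, for slowly recurrent CE maps~\cite{ABC22}, and for semi-hyperbolic maps in $\Rat_d$~\cite{Asp16}.

A TCE map $f$ with $J(f)=\CC$ has a unique invariant probability measure $\nu_f$ that is absolutely continuous with respect to area~\cite{PR07}.

\begin{theorem}\label{thm:stat}
In a full family, almost every map $f$ that satisfies the TCE condition and $J(f)=\CC$ has the following properties at each critical point $c$.
\begin{enumerate}[1.]
\item The measures $\frac1n\sum_{j=1}^{n}\delta_{f^j(c)}$ converge weakly to $\nu_f$.
\item $\displaystyle\lim_{n\to\infty}\frac1n\log|Df^n(f(c))|=\int\log|Df|\,d\nu_f>0$.
\item The slow recurrence condition of~\cite{LW06} holds: with $d_j:=\dist(f^j(c),\Crit(f))$,
$$\lim_{\delta\to0^+}\liminf_{n\to\infty}\frac1n\sum_{1\le j\le n,\ d_j<\delta}\log d_j=0 .$$
\item For every critical point $c'$,
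$$\limsup_{n\to\infty}\frac{-\log\dist(f^n(c),c')}{\log n}=\frac12 .$$
\end{enumerate}
\end{theorem}

We do not prove the conjecture that almost every rational map is hyperbolic or CE. Theorem~\ref{thm:main} shows that it is equivalent to the assertion that almost every rational map satisfies the purely topological TCE condition.

\begin{remark}
The perturbation arguments of~\cite{Asp24,ABC22} rest on Levin's transversality theorem~\cite{Lev14}, which requires $\sum_n|Df^n(f(c))|^{-1}<\infty$. For a TCE map the lower Lyapunov exponent of a critical value can be $-\infty$, see~\cite[\S1.1]{PR07}, so that theorem is not available. We use an area estimate instead. If the critical orbits barely move up to time $N$ along a holomorphic disc of maps, then a part of the dynamics carrying all but an exponentially small amount of area persists along the disc. This part cannot gain more area than was missing, and subharmonicity then forces the disc to be exponentially small. It follows that each critical orbit in the Julia set reaches a definite size on a parameter ball of radius $r$ within time $O(\log(1/r))$. From there on, we use the statistical properties that the TCE condition already provides, and no inductive control of derivatives is needed.
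\end{remark}

\begin{remark}
Several ingredients have precedents. The subharmonicity of area and of pressure under holomorphic motions is used in~\cite{Ast94,EH95,Ran93}. Our selection of scales is the one behind the mean porosity of Julia sets~\cite{PRo98}, and it yields a form of the large scale condition of~\cite{AGMV19}. Shrinking neighborhoods come from~\cite{Prz98}, and the approximation of multipliers along homoclinic orbits appears in~\cite{JX23}. The transfer of phase space estimates to parameter space by the Borel-Cantelli lemma follows the philosophy of~\cite{AM05}.
\end{remark}

\subsection{Organization}
Section~\ref{sec:prelim} collects known facts about TCE maps and full families. In Section~\ref{sec:fatou} we prove the area estimate, deduce that critical orbits reach the large scale, and prove Theorem~\ref{thm:fatou}. In Section~\ref{sec:stat} we prove Theorems~\ref{thm:stat} and~\ref{thm:main} and Corollary~\ref{cor:inv}.

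\section{Preliminaries}\label{sec:prelim}
The sphere has diameter $\pi$, and $|X|$ is the spherical area of $X$, normalized by $|\CC|=1$. A \emph{pull-back} of a set $X$ by $f^n$ is a component of $f^{-n}(X)$. Inverse branches are always holomorphic, and hence univalent. The letters $C$ and $\theta$ denote positive constants that may change from line to line.

\subsection{The Topological Collet-Eckmann condition}
Given $r>0$, the \emph{criticality} of $f^m$ at $x$ is the number of $j$ in $\{0,\dots,m-1\}$ for which the pull-back of $B(f^m(x),r)$ by $f^{m-j}$ containing $f^j(x)$ meets $\Crit(f)$. The map $f$ satisfies the \emph{TCE condition} if there are $r,D,\theta>0$ such that, for each $x$ in $J(f)$, the times $m$ with criticality at most $D$ have lower density at least $\theta$. This condition is invariant under topological conjugacy.

\begin{lemma}[\cite{PRS03}, \cite{PRo98}]\label{l:tce}
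The TCE condition is equivalent to each of the following.
\begin{enumerate}[1.]
\item There are $r_0>0$ and $\mu>1$ such that, for $x$ in $J(f)$ and $n\ge1$, every pull-back of $B(x,r_0)$ by $f^n$ has diameter at most $\mu^{-n}$.
\item There is $\mu>1$ such that every periodic point in $J(f)$ of period $n$ has a multiplier of modulus at least $\mu^n$.
\item The Lyapunov exponents of the invariant probability measures on $J(f)$ have a positive lower bound.
\end{enumerate}
If $f$ satisfies TCE, then it has no indifferent cycle and its Fatou set is the union of the attracting basins. Moreover, either $J(f)=\CC$ or the upper box dimension of $J(f)$ is less than $2$.
\end{lemma}

The last assertion is the porosity theorem of~\cite{PRo98}, whose proof uses CE only through TCE. By part~1, for each $\eps>0$ all pull-backs of sufficiently small balls centered in $J(f)$ have diameter at most $\eps$.

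\subsection{Induced maps and invariant measures}
Let $\sT$ be the set of TCE maps with $J(f)=\CC$ for which no critical point is mapped to a critical point by an iterate. By part~2 of Lemma~\ref{l:tce}, it is a Borel set.

Suppose that we are given simply connected neighborhoods $V^c\Subset\hV^c$ of the critical points, with the $\hV^c$ pairwise disjoint, and put $V:=\bigcup_cV^c$. An integer $m\ge1$ is a \emph{return time} of $z\in V$ if $f^m(z)$ lies in some $V^c$ and $f^m$ has an inverse branch on $\hV^c$ sending $f^m(z)$ to $z$. Let $R(z)$ be the least return time, and put $F(z):=f^{R(z)}(z)$.

\begin{lemma}[\cite{PR07}]\label{l:induced}
For $f$ in $\sT$ these neighborhoods can be chosen arbitrarily small and with the following properties.
\begin{enumerate}[1.]
\item On each component $W$ of the domain of $F$ the function $R$ is constant, and $F$ maps $W$ conformally onto some $V^c$. The inverse of $F|_W$ extends to $\hV^c$ and maps it into $V$.
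\item $F$ is defined almost everywhere on $V$, and $|\{R>n\}|\le Ce^{-\theta n}$.
\item $F$ preserves a probability measure $\sigma$ whose density on $V$ is bounded away from $0$ and $\infty$.
\end{enumerate}
\end{lemma}

This is the canonical induced map of a nice couple, see~\cite[\S4]{PR07}. The Key Lemma of that paper says that the points of $V$ whose $F$-orbit is not defined have Hausdorff dimension less than $2$, and that $\sum_W(\diam W)^s<\infty$ for some $s<2$. Together with $\diam W\le\mu^{-R|_W}$, this gives part~2. Part~3 is the usual consequence of bounded distortion and of the topological mixing of $F$, which is also proved there. We always take $\diam\hV^c<r_0$.

If $m<m'$ are return times of $z$, then $m'-m$ is a return time of $f^m(z)$. Hence every return time $m$ of $z$ corresponds to an iterate of $F$: $f^m(z)=F^n(z)$, with $m=R(z)+\dots+R(F^{n-1}(z))$.

\begin{lemma}[Theorems A--C, \cite{PR07}]\label{l:mixing}
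For $f$ in $\sT$ the density of $\nu_f$ is bounded below by a positive constant. There are $C,\theta>0$ such that, for $\varphi$ bounded and $\psi$ Lipschitz,
$$\Big|\int(\varphi\circ f^n)\psi\,d\nu_f-\int\varphi\,d\nu_f\int\psi\,d\nu_f\Big|\le C\sup|\varphi|\,\|\psi\|_{\rm Lip}\,e^{-\theta n}.$$
\end{lemma}

We call $j$ a \emph{$\delta$-univalent time} of $z$ if $f^j$ has an inverse branch on $B(f^j(z),\delta)$ sending $f^j(z)$ to $z$.

\begin{lemma}\label{l:univalent}
For $f$ in $\sT$ there is $\delta_0>0$ with the following property. For each $j_0\ge1$ there are $C,\theta>0$ such that, for all $n$, the points with no $\delta_0$-univalent time in $[j_0,n]$ have area at most $Ce^{-\theta n}$.
\end{lemma}

\begin{proof}
Choose $\delta_0$ so that $\hV^c$ contains the $\delta_0$-neighborhood of $V^c$ for each $c$, and $n_0$ so that $f^{n_0}(V)=\CC$. Put $q:=n_0+j_0$ and $R_q:=\sum_{i<q}R\circ F^i\ge q$. Then $\sigma\{R_q>n\}\le q\,\sigma\{R>n/q\}$ decays exponentially. If $R_q(y)\le n$, then $R_q(y)-n_0$ is a $\delta_0$-univalent time of $f^{n_0}(y)$ in $[j_0,n]$. Since $f^{n_0}$ is Lipschitz, the lemma follows.
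\end{proof}

\subsection{Generic parameters}
We write $f_\la$ for the map corresponding to a point $\la$ of $\Lambda$.

\begin{lemma}\label{l:generic}
A full family $\Lambda$ has a subset $\Lambda_*$ of full measure such that every $\la_0$ in $\Lambda_*$ has the following properties.
\begin{enumerate}[1.]
\item Near $\la_0$ the variety $\Lambda$ is smooth, and the critical points are holomorphic functions $c(\la)$ with constant multiplicities. Those that are periodic at $\la_0$ remain periodic nearby. The other $k$ have, at $\la_0$, infinite orbits that do not return to the critical set.
\item If $f_{\la_0}$ has no indifferent cycle, then it has $k$ cycles whose multipliers, as functions of $\la$, have linearly independent differentials at $\la_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over a Zariski open subset of $\Lambda$ the critical points form an unbranched covering. Each relation $f^n(c)=c$ holds either on the whole of a component of this covering or on a proper subvariety of it. Removing countably many proper subvarieties from $\Lambda$ gives part~1.

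By McMullen's theorem~\cite[Corollary~2.3]{McM87}, for large $n$ the symmetric functions of the multipliers at the fixed points of $f,\dots,f^n$ define a map on the space of conjugacy classes that is finite-to-one outside the flexible Latt\`es locus. A full family is not contained in that locus, since Latt\`es maps have strictly preperiodic critical points. So this map has rank $k$ on a Zariski open subset of $\Lambda$. In the absence of indifferent cycles each multiplier is holomorphic near $\la_0$, and part~2 follows.
\end{proof}

\subsection{Distortion}
We use Koebe's distortion theorem for univalent maps on small balls whose images lie in $\C$ or have diameter at most $1$. We also use the following consequence of Rouch\'e's theorem.

\begin{lemma}\label{l:rouche}
For each small $\delta>0$ there is $\eps>0$ with the following property. If $g:B(x,2\delta)\to\CC$ is holomorphic and $\dist(g(w),w)\le\eps$ for all $w$, then $g$ has an inverse branch on $B(g(x),\delta)$ sending $g(x)$ to $x$.
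\end{lemma}

\section{Proof of Theorem~\ref{thm:fatou}}\label{sec:fatou}
Let $\Lambda$ be a full family, and let $\la_0$ in $\Lambda_*$ be such that $f:=f_{\la_0}$ satisfies TCE and $\Crit'(f)\neq\emptyset$. Let $r_0$ and $\mu$ be as in part~1 of Lemma~\ref{l:tce}. We work in a holomorphic chart of $\Lambda$, and write $\bB(r)$ for the Euclidean ball of radius $r$ about $\la_0$. For a critical point $c$ put $\xi^c_n(\la):=f_\la^n(c(\la))$. Fix $M\ge3$ such that, for $\la,\la'$ near $\la_0$ and $j\ge0$,
\begin{equation}\label{e:lip}
\dist(f_\la^j(z),f_{\la'}^j(w))\le M^j\big(\dist(z,w)+|\la-\la'|\big).
\end{equation}

All of our theorems depend on the following proposition.

\begin{proposition}\label{p:scale}
For every $c$ in $\Crit'(f)$ there are $A'>0$, radii $r_i\to0$, and integers $m_i\to\infty$ with $m_i\le A'\log(1/r_i)$, such that the maps
$$u\mapsto\xi^c_{m_i}(\la_0+r_iu)$$
converge locally uniformly on the unit ball to a non-constant holomorphic map.
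\end{proposition}

The main step is Lemma~\ref{l:area} below. We prove it in \S\S\ref{ss:fatoucase} and~\ref{ss:spherecase}, and deduce the proposition and the theorem in \S\ref{ss:end}.

\subsection{Stationary discs}
Fix $\alpha$ with $0<\alpha<\log\mu/(2\log M)$.

\begin{lemma}\label{l:shadow}
For every $\eps$ in $(0,r_0/2]$ there is $\delta>0$ such that the following holds for all small $r$. Let $Y$ be a connected space, and let $\la:Y\to\bB(r)$ and $y:Y\to\CC$ be continuous, with $\la(s_0)=\la_0$ and $y(s_0)\in J(f)$ for some $s_0$. Put
$$K_n:=\{f^n_{\la(s)}(y(s)):s\in Y\}.$$
If $\diam K_{n_*}\le\delta$, then $\diam K_n\le\eps$ for $0\le n\le n_*$, and $\diam K_n\le r^\alpha$ for $0\le n\le n_*-\log(1/r)$.
\end{lemma}

\begin{proof}
Choose $\delta\le\eps$ so that all pull-backs of balls of radius $2\delta$ centered in $J(f)$ have diameter at most $\eps$. Put $m:=\lfloor\log(1/r)/(2\log M)\rfloor$. Each $K_n$ is connected and contains the point $x_n:=f^n(y(s_0))$ of $J(f)$. By~\eqref{e:lip}, for $j\le m$ the set $f^j(K_n)$ lies within distance $\sqrt r$ of $K_{n+j}$.

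If $n_*-m\le n\le n_*$, then $f^{n_*-n}(K_n)\subset B(x_{n_*},2\delta)$, so $\diam K_n\le\eps$. For $n\le n_*-m$ we use downward induction. From $\diam K_{n+m}\le\eps$ we get $f^m(K_n)\subset B(x_{n+m},r_0)$, and therefore $\diam K_n\le\mu^{-m}\le r^\alpha\le\eps$.
\end{proof}

We next write down equations that fix the dynamics in the Fatou set. Near each point of an attracting cycle choose a local coordinate $\zeta_\la$, depending holomorphically on $\la$, as follows.

For a superattracting cycle, which persists with the same local degrees by Lemma~\ref{l:generic}, take a B\"ottcher coordinate at each point of the cycle. In these coordinates $f_\la$ is a monomial that does not depend on $\la$.

Any other attracting cycle attracts a critical point $c$, which has an infinite orbit. Take a Koenigs coordinate at one point of the cycle, normalized so that $\zeta_\la(\xi^c_{n_c}(\la))$ is constant for a suitable large $n_c$. Pull it back around the cycle by $f_\la$. In these coordinates $f_\la$ depends on $\la$ only through the multiplier. We call $c$ the \emph{normalizing} critical point of the cycle.

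The maps $h_\la:=\zeta_\la^{-1}\circ\zeta_{\la_0}$ are injective on a forward invariant neighborhood $T_0$ of the attracting cycles, for $\la$ near $\la_0$. For each remaining non-periodic critical point $c$ in the Fatou set, choose $n_c$ with $f^{n_c}(c)\in T_0$. The \emph{Fatou equations} are the following conditions on $\la$:
\begin{itemize}
\item each attracting cycle that is not superattracting has the same multiplier as at $\la_0$;
\item $\xi^c_{n_c}(\la)=h_\la(f^{n_c}(c))$ for each non-periodic critical point $c$ in the Fatou set that is not normalizing.
\end{itemize}
There are $k-\#\Crit'(f)$ of them, and none if $J(f)=\CC$. If $\la$ solves them, then $h_\la\circ f=f_\la\circ h_\la$ on $T_0$. Moreover $\xi_n^c(\la)=h_\la(f^n(c))$ for every critical point $c$ in the Fatou set and all $n\ge n_c$, where $n_c:=0$ if $c$ is periodic.

\begin{definition}
Given $A>0$ and $r>0$, put $N:=\lceil A\log(1/r)\rceil$. A holomorphic map $\gamma:\D\to\bB(r)$ with $\gamma(0)=\la_0$ is \emph{stationary} if its values solve the Fatou equations and
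$$\dist\big(\xi^c_n(\gamma(t)),f^n(c)\big)\le r^\alpha\qquad(c\in\Crit'(f),\ 0\le n\le N,\ t\in\D).$$
\end{definition}

For a bounded holomorphic function $u$ on $\D$, let $\|u\|^2$ be the limit as $s\to1$ of the mean of $|u|^2$ on the circle $|t|=s$. Then $\|u\|^2=|u(0)|^2+\|u-u(0)\|^2$.

\begin{lemma}\label{l:area}
There are $C,\theta>0$ and holomorphic functions $\rho_1,\dots,\rho_k$ near $\la_0$, with linearly independent differentials at $\la_0$, such that the following holds. For every $A>0$, every sufficiently small $r$ and every stationary $\gamma$,
$$\|\rho_l\circ\gamma-\rho_l(\la_0)\|^2\le Ce^{-\theta N}\qquad(1\le l\le k).$$
\end{lemma}

In the proof we write $f_t$, $c(t)$, $h_t$ for $f_{\gamma(t)}$, $c(\gamma(t))$, $h_{\gamma(t)}$. Constants do not depend on $A$, $r$ or $\gamma$, but how small $r$ must be may depend on $A$.

\subsection{Proof of Lemma~\ref{l:area} when $J(f)\ne\CC$}\label{ss:fatoucase}
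Let $T\Subset T_0$ be an open forward invariant neighborhood of the attracting cycles. Take it so small that $\overline T$ contains no point $f^n(c)$ with $c$ a critical point in the Fatou set and $n<n_c$. Let $P$ be the finite set of critical values of $f^N$, and put $\Omega:=f^{-N}(T\setminus P)$.

\smallskip\noindent\emph{Step 1: the set $\Omega$ has almost full area.}
There is $n_1$ such that $f^{n_1}$ maps every point at distance at least $r_0$ from $J(f)$ into $T$. If $f^N(z)\notin T$, then $f^{N-n_1}(z)$ is within $r_0$ of $J(f)$, so $z$ is within $\mu^{-(N-n_1)}$ of $J(f)$. The upper box dimension of $J(f)$ is less than $2$, so
\begin{equation}\label{e:omega}
|\CC\setminus\Omega|\le Ce^{-\theta N}.
\end{equation}

\smallskip\noindent\emph{Step 2: the set $\Omega$ moves conformally.}
For $x$ in $T\setminus P$ and $t$ in $\D$, the point $h_t(x)$ is not a critical value of $f_t^N$. Indeed, for $c$ in $\Crit'(f)$ and $n\le N$, the point $f^n_t(c(t))$ is within $r^\alpha$ of $J(f)$, and so is not in $h_t(T)$. For $c$ in the Fatou set, $f_t^n(c(t))$ is outside $h_t(T)$ if $n<n_c$, by continuity, and equals $h_t(f^n(c))$ if $n\ge n_c$.

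Since $\D$ is simply connected, for each $z$ in $\Omega$ there is a unique holomorphic map $t\mapsto H_t(z)$ with
$$f_t^N(H_t(z))=h_t(f^N(z)),\qquad H_0(z)=z .$$
It is also holomorphic in $z$. By uniqueness of lifts, $H_t$ is injective and agrees with $h_t$ on $T\cap\Omega$. As $T\setminus\Omega$ is finite, $H_t$ extends by $h_t$ to a univalent map on $\Omega\cup T$.

\smallskip\noindent\emph{Step 3: the motion is close to M\"obius.}
After a rotation of the sphere, $\infty$ is an attracting periodic point of $f$, of period $q$ say. Choose $b$ with $\{|z|>b\}\subset T$. Let $\tau_\la$ be the M\"obius map with the same $2$-jet as $h_\la$ at $\infty$. It is holomorphic in $\la$, and $\tau_{\la_0}$ is the identity. The map $G_t:=\tau_{\gamma(t)}^{-1}\circ H_t$ is univalent on $\Omega\cup T$, and $G_t(z)=z+O(1/z)$ at $\infty$. Using Euclidean derivatives and areas, put
$$I(t):=\int_{|z|>b}|G_t'-1|^2 .$$
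By the area theorem, the complement of $G_t(\{|z|>b\})$ in $\C$ has area $\pi b^2-I(t)$. This complement contains the image of $\Omega_b:=\Omega\cap\{|z|<b\}$, so
$$I(t)\le\pi b^2-\int_{\Omega_b}|G_t'|^2 .$$
For fixed $z$ the function $|G_t'(z)|^2$ is subharmonic in $t$ and equals $1$ at $t=0$. By~\eqref{e:omega}, the mean of $I$ on every circle $|t|=s$ is therefore at most $Ce^{-\theta N}$. Also, the Cauchy-Schwarz inequality for the Laurent coefficients gives $|G_t(z)-z|^2\le CI(t)$ for $|z|\ge2b$.

\smallskip\noindent\emph{Step 4: conclusion.}
The map $g_t:=\tau_{\gamma(t)}^{-1}\circ f_t^q\circ\tau_{\gamma(t)}$ is within $O(r)$ of $f^q$ in $\Rat_{d^q}$, and $g_t\circ G_t=G_t\circ f^q$ on $T$. Fix $2d^q+1$ distinct points $z_i$ so close to $\infty$ that $|z_i|$ and $|f^q(z_i)|$ exceed $2b$. By Step~3,
$$\dist(g_t(z_i),f^q(z_i))^2\le CI(t).$$
The values at the $z_i$ are local coordinates on $\Rat_{d^q}$ near $f^q$. Indeed, this space has dimension $2d^q+1$, and a tangent vector is a section of a line bundle of degree $2d^q$. Hence the squared distance from $g_t$ to $f^q$ in $\Rat_{d^q}$ is at most $CI(t)$.

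Take the $k$ cycles given by Lemma~\ref{l:generic}. None is superattracting, since such cycles have constant multiplier. So the $q$-th powers $\rho_1,\dots,\rho_k$ of their multipliers also have independent differentials. Each $\rho_l(\gamma(t))$ is the multiplier of an iterate of $g_t$ at a simple fixed point, and is thus the value at $g_t$ of a fixed holomorphic function defined near $f^q$. Therefore $|\rho_l(\gamma(t))-\rho_l(\la_0)|^2\le CI(t)$. Taking means over circles proves the lemma in this case.\qed

\subsection{Proof of Lemma~\ref{l:area} when $J(f)=\CC$}\label{ss:spherecase}
In this case $f$ is in $\sT$. All its cycles are repelling, and none meets a critical orbit. Let $F$ be given by Lemma~\ref{l:induced}, and choose simply connected domains $U^c$ with $V^c\Subset U^c\Subset\hV^c$.

Let $p$ be a periodic point of $F$, and let $f^m$ be the iterate of $f$ that corresponds to its least period under $F$. We denote by $\rho_p(\la)$ the multiplier of $f_\la^m$ at the continuation of $p$.

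\begin{lemma}\label{l:span}
There are $k$ periodic points $p$ of $F$ such that the functions $\rho_p$ have linearly independent differentials at $\la_0$.
\end{lemma}

\begin{proof}
Let $x$ be a periodic point of $f$, with multiplier $\rho(\la)$. By Lemma~\ref{l:generic}, it suffices to show that $d\rho$ lies in the span of the $d\rho_p$ at $\la_0$.

Preimages of $x$ are dense, and $x$ is not a critical value of any iterate. So on a neighborhood of the closure of a small disc $X$ about $x$ there are inverse branches $\chi_c$ of iterates of $f$ with $\chi_c(X)\Subset V^c$, one for each $c$. There is also the inverse branch $\phi$ along the cycle, with $\phi(x)=x$ and $\phi(X)\Subset X$.

Take a point of $V$ that has arbitrarily large return times and is mapped into $X$ by some $f^{n_0}$. Composing $f^{n_0}$ with the branch of a large return time gives, for some $c$, an inverse branch $\omega$ of an iterate of $f$ on $\hV^c$ with $\omega(\hV^c)\Subset X$. For each $n$, the inverse branch $\chi_c\circ\phi^n\circ\omega$ maps $\hV^c$ into $V^c$ and has a fixed point $p_n$. Its order is a return time of $p_n$, so $p_n$ is periodic under $F$.

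The branches $\chi_c|_X$, $\phi|_X$ and $\omega|_{U^c}$ persist, with the same inclusions, for $\la$ in a neighborhood of $\la_0$ that does not depend on $n$. Let $\widetilde\rho_n(\la)$ be the reciprocal of the derivative of their composition at its fixed point. It is a power of $\rho_{p_n}(\la)$. By Koebe's theorem applied to $\phi^n$, we have $\log|\widetilde\rho_n|=n\log|\rho|+O(1)$, uniformly in $n$ and $\la$. These functions are pluriharmonic, so $\frac1n\,d\widetilde\rho_n/\widetilde\rho_n\to d\rho/\rho$ at $\la_0$. The span is closed, being of finite dimension, and so it contains $d\rho$.
\end{proof}

Fix $\eps\le r_0/2$ so small that, for each critical point $c$, the closed $\eps$-neighborhood $Q^c$ of $V^c$ lies in $U^c$, and $c$ is the only preimage of $f(c)$ in $B(c,3\eps)$.

\begin{lemma}\label{l:persist}
Let $r$ be small and $\gamma$ stationary. Let $\phi$ be an inverse branch of $f^n$ on some $\hV^{c_0}$, with $n\le N$. Then there are inverse branches $\phi_t$ of $f_t^n$ on $U^{c_0}$, holomorphic in $t\in\D$, with $\phi_0=\phi$ and $\dist(\phi_t,\phi)\le\eps$.
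\end{lemma}

\begin{proof}
Put $\eta:=r^\alpha$, and let $O_j$ be the set of points at distance greater than $2j\eta$ from the complement of $\hV^{c_0}$. Since $N\eta\to0$ as $r\to0$, we have $U^{c_0}\subset O_N$. We show by induction on $j\le n$ that the branch $\phi^{(j)}:=f^{n-j}\circ\phi$ continues to an inverse branch $\phi_t^{(j)}$ of $f_t^j$, holomorphic on $\D\times O_j$. For $j=0$ it is the identity.

Assume this for some $j<n$. Fix $x$ in $O_{j+1}$ and a path $t(s)$ in $\D$ starting at $0$. Continue the solution $y(s)$ of
$$f_{t(s)}(y(s))=\phi^{(j)}_{t(s)}(x),\qquad y(0)=\phi^{(j+1)}(x).$$
By the implicit function theorem this is possible unless, at some first $s_1$, the solution converges to a critical point $c(t_1)$, where $t_1=t(s_1)$. Suppose that this happens, and put $v(t):=f_t(c(t))$ and $x(t):=f_t^j(v(t))$.

We have $x(t_1)=x$. As $\gamma$ is stationary, $x(t)$ is within $2\eta$ of $x$, and hence in $O_j$, for all $t$. Both $v(t)$ and $\phi^{(j)}_t(x(t))$ solve the equation $f_t^j(\cdot)=x(t)$, and the latter is a simple root. They agree at $t_1$, hence near $t_1$, hence on all of $\D$. In particular $f(c)=\phi^{(j)}(x(0))$. Thus $y':=\phi^{(j+1)}(x(0))$ is a preimage of $f(c)$ that is not a critical point.

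Lemma~\ref{l:shadow}, applied with $Y=[0,s_1]$ and $K_{j+1}=\{x\}$, gives $\dist(y(0),c(t_1))\le\eps$. We also have $\dist(y(0),y')\le\eps$, because both points lie in one pull-back of $B(x,2\eta)$. So for small $r$ the point $y'$ lies in $B(c,3\eps)$, which contradicts the choice of $\eps$.

The solution therefore continues along every path, and it depends holomorphically on $x$. The monodromy theorem completes the induction. The bound on $\dist(\phi_t,\phi)$ follows from Lemma~\ref{l:shadow} with $Y=\D$.
\end{proof}

By Lemma~\ref{l:span}, it remains to prove the estimate of Lemma~\ref{l:area} for $\rho=\rho_p$, where $p$ is a fixed periodic point of $F$. Let $V^c$ be the component of $V$ that contains $p$. We use Euclidean derivatives and areas in a M\"obius coordinate in which $\hV^c$ is bounded.

Call the inverse branches of $F$ \emph{letters}. A \emph{word} $w$ is a finite sequence of letters that can be composed, and $\phi_w$ is their composition. The \emph{time} of $w$ is the order of the iterate of $f$ that $\phi_w$ inverts. A word is \emph{short} if each of its letters has time at most $N$. By Lemma~\ref{l:persist}, each short letter continues to maps that send some $U^{c'}$ into some $Q^{c''}\subset U^{c''}$. So every short word has a continuation $\phi_{w,t}$, however many letters it has.

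Two different words with the same domain and time define different branches, since the $F$-itinerary of a point in the image begins with the word. By uniqueness of the continuation of simple roots, two such short words define different branches for every $t$. Their images are then disjoint.

Let $a$ be the word of one least period of $p$. It is short when $r$ is small. The map $\phi_{a,t}$ sends $U^c$ into $Q^c$, so it contracts the hyperbolic metric of $U^c$ by a factor $\vartheta<1$ independent of $t$. Its fixed point $p_t$ is the continuation of $p$. For a large integer $L$, to be chosen below, put
$$Y:=\phi_a^L(V^c),\qquad Y_t:=\phi_{a,t}^L(U^c).$$
Then $p_t\in Y_t$, $\diam Y_t\le C\vartheta^L$, and $\area Y\ge C^{-1}|\rho(\la_0)|^{-2L}$.

Let $\cR$ be the set of non-empty words $w$ such that $wa^L$ is a word in which $a^L$ occurs exactly twice, at the beginning and at the end. The sets $\phi_w(Y)$, $w\in\cR$, are the domains of the branches of the first return map of $F$ to $Y$. By Poincar\'e recurrence they partition $Y$ up to a null set. The word $a$ belongs to $\cR$ because it corresponds to the least period of $p$. Let $\cR_N$ be the set of short words in $\cR$, and for $w$ in $\cR_N$ put
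$$u_w(t):=\phi_{w,t}'(p_t).$$
These functions are holomorphic on $\D$, and $u_a=1/(\rho\circ\gamma)$. Since $wa^L$ begins with $a^L$, we have $\phi_{w,t}(Y_t)\subset Y_t$. By Koebe's theorem on $U^c$,
\begin{equation}\label{e:koebe}
|\phi_{w,t}'(x)|=(1+O(\vartheta^L))\,|u_w(t)|\qquad(x\in Y_t).
\end{equation}

\smallskip\noindent\emph{An upper bound for every $t$.}
Let $\cR'$ be a finite subset of $\cR_N$, and let $m$ be the largest time of its words. Different $n$-tuples in $\cR'$ concatenate to different words, because the occurrences of $a^L$ in $w_1\cdots w_na^L$ determine the tuple. These words have times at most $nm$, and those with the same time map $U^c$ onto disjoint subsets of $U^c$. The area of each image is at least a constant times the square of the modulus of the derivative at $p_t\in Q^c$. So~\eqref{e:koebe} and the chain rule give
$$\Big((1-C\vartheta^L)\sum_{w\in\cR'}|u_w(t)|^2\Big)^n\le Cnm .$$
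Taking $n$-th roots and letting $n\to\infty$, we obtain
\begin{equation}\label{e:upper}
\sum_{w\in\cR_N}|u_w(t)|^2\le1+C\vartheta^L\qquad(t\in\D).
\end{equation}

\smallskip\noindent\emph{A lower bound at $t=0$.}
Let $Y^{(i)}$ be the set of points of $Y$ that do not return to $Y$ in the first $i$ iterates of $F$. Decomposing orbits according to their last visit to $Y$, as in the proof of Kac's formula, gives
$$\sum_{i\ge0}\sigma\big(Y^{(i)}\cap F^{-i}\{R>N\}\big)\le\sigma\{R>N\}\le Ce^{-\theta N}.$$
Hence the sets $\phi_w(Y)$ with $w\in\cR\setminus\cR_N$ have total area at most $Ce^{-\theta N}$. Using~\eqref{e:koebe} on $Y\subset Y_0$ and dividing by $\area Y$, we obtain
\begin{equation}\label{e:lower}
\sum_{w\in\cR_N}|u_w(0)|^2\ge1-C\vartheta^L-C|\rho(\la_0)|^{2L}e^{-\theta N}.
\end{equation}

Now choose $L:=\lfloor\theta N/(4\log|\rho(\la_0)|)\rfloor$. By~\eqref{e:upper} and~\eqref{e:lower}, for some $\theta'>0$,
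$$\|u_a-u_a(0)\|^2\le\sum_{w\in\cR_N}\big(\|u_w\|^2-|u_w(0)|^2\big)\le Ce^{-\theta'N}.$$
Since $u_a=1/(\rho\circ\gamma)$ and $\rho$ is bounded near $\la_0$, this completes the proof of Lemma~\ref{l:area}.\qed

\subsection{Reaching the large scale}\label{ss:end}
\begin{proof}[Proof of Proposition~\ref{p:scale}]
Let $\theta$ and $\rho_1,\dots,\rho_k$ be given by Lemma~\ref{l:area}, and put $A:=3/\theta$. Let $\delta<1$ be given by Lemma~\ref{l:shadow} for $\eps=r_0/2$, and put $N':=N+\lceil\log(1/r)\rceil$. We first show that, for all small $r$,
\begin{equation}\label{e:big}
\diam\xi^c_{N'}(\bB(r))>\delta .
\end{equation}

Choose an affine subspace $\Sigma$ of dimension $k$ through $\la_0$ on which the differentials of the $\rho_l$ are independent. For $\la$ in $\Sigma$ near $\la_0$,
\begin{equation}\label{e:coord}
|\la-\la_0|^2\le C\sum_l|\rho_l(\la)-\rho_l(\la_0)|^2 .
\end{equation}
On $\Sigma\cap\bB(2r)$ impose the Fatou equations and the equations
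$$\xi^{c'}_{N'}(\la)=\xi^{c'}_{N'}(\la_0)\qquad(c'\in\Crit'(f)\setminus\{c\}).$$
These are $k-1$ equations, and $\la_0$ solves them. So the solution set contains an irreducible analytic curve $Z$ through $\la_0$ that is closed in $\bB(2r)$.

In the normalization of $Z$, let $S$ be a component of the preimage of $\bB(r)$ that contains a point over $\la_0$. The universal cover of $S$ is $\D$, since $S$ carries a non-constant bounded holomorphic function. This gives a holomorphic map $\gamma:\D\to Z\cap\bB(r)$ with $\gamma(0)=\la_0$. It has radial limits almost everywhere, and they lie on $\partial\bB(r)$. Indeed, if a radial limit were in $\bB(r)$, the image of that radius would converge in $S$. By the covering property the radius would then converge in $\D$, which is absurd. Hence $\|\gamma-\la_0\|=r$.

If~\eqref{e:big} fails, then Lemma~\ref{l:shadow}, applied to each point of $\Crit'(f)$ with $Y=\D$ and $n_*=N'$, shows that $\gamma$ is stationary. By~\eqref{e:coord} and Lemma~\ref{l:area},
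$$r^2=\|\gamma-\la_0\|^2\le Ce^{-\theta N}\le Cr^3 .$$
This is false for small $r$, so~\eqref{e:big} holds.

Let $n(r)$ be the least $n$ with $\diam\xi^c_n(\bB(r))>\delta$. It increases to infinity as $r$ decreases to $0$, and by~\eqref{e:big} it is at most $A'\log(1/r)$ for some $A'$. Hence there are an integer $n_1$ and dyadic radii $r_i\to0$ with $n(r_i/2)-n(r_i)<n_1$. Put $m_i:=n(r_i)-1$. The maps $u\mapsto\xi^c_{m_i}(\la_0+r_iu)$ have images of diameter at most $\delta$, so a subsequence converges. If the limit were constant, then by~\eqref{e:lip} the diameter of $\xi^c_{m_i+j}(\bB(r_i/2))$ would tend to $0$ for each $j\le n_1$. This contradicts $n(r_i/2)\le m_i+n_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fatou}]
The set $\Lambda_*$ is covered by countably many charts in which the critical points are holomorphic functions. Fix such a chart and a critical point $c(\la)$. Let $X$ be the closed set of parameters for which the orbit of $c(\la)$ does not converge to an attracting cycle.

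Suppose that $\la_0\in X\cap\Lambda_*$ and that $f_{\la_0}$ satisfies TCE and has non-empty Fatou set. Then $c(\la_0)\in J(f_{\la_0})$, and this Julia set is nowhere dense. The limit map in Proposition~\ref{p:scale} is open, so it sends some closed ball $B'$, contained in the unit ball, into an attracting basin. A compact subset of an attracting basin remains in the basin after a small perturbation. Hence $\la_0+r_iB'$ is disjoint from $X$ for large $i$, and $\la_0$ is not a density point of $X$. By the Lebesgue density theorem, such parameters $\la_0$ form a null set.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:stat}}\label{sec:stat}
We first consider one-parameter families. Let $\Delta\subset\C$ be a disc, and let $(f_t)$ be a holomorphic family of rational maps defined near $\overline\Delta$. Assume that its critical points are holomorphic functions of $t$ with constant multiplicities. Fix one of them, $c(t)$, and put $\xi_n(t):=f_t^n(c(t))$. Let $M$ satisfy~\eqref{e:lip} on $\Delta$.

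\begin{definition}
An integer $m$ is a \emph{$(\delta,\kappa)$-good time} of $t\in\Delta$ if $\xi_m$ has an inverse branch $\psi:B(\xi_m(t),\delta)\to\Delta$ that sends $\xi_m(t)$ to $t$ and whose image has diameter at most $e^{-\kappa m}$.
\end{definition}

This property is preserved when $\delta$ and $\kappa$ decrease. By Montel's theorem it is a closed condition on $t$.

\begin{proposition}\label{p:typical}
Consider the parameters $t$ in $\Delta$ such that $f_t\in\sT$ and $t$ has infinitely many $(\delta,\kappa)$-good times for some $\delta,\kappa>0$. For almost every such $t$, the following hold.
\begin{enumerate}[(a)]
\item There is $b>0$ with $\dist(\xi_n(t),\Crit(f_t))\ge n^{-b}$ for all large $n$.
\item Parts 1--3 of Theorem~\ref{thm:stat} hold for $f_t$ and $c(t)$.
\item If $f_t$ satisfies the polynomial recurrence condition with some exponent, then part~4 holds too.
\end{enumerate}
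\end{proposition}

\begin{proof}
We begin by making the constants uniform. For a parameter $t$ as in the statement, take $r_0$, $\mu$ and $\delta_0$ from Lemmas~\ref{l:tce} and~\ref{l:univalent}. Decrease $\delta$ and $\kappa$ so that $\delta$ is small, $4\delta\le\min\{r_0,\delta_0\}$, and $2\kappa\le\log\mu$. Choose a large $j_0$, depending only on $\delta$ and $\kappa$. Then take the constants of Lemmas~\ref{l:mixing} and~\ref{l:univalent}. All of these numbers can be chosen rational. So it suffices to treat a set $E$ of parameters for which they are the same.

From now on ``good'' means $(\delta,\kappa)$-good, and $\Leb$ denotes outer Lebesgue measure on $\Delta$. We write $\nu_t:=\nu_{f_t}$ and $L(m):=\lceil(2/\theta)\log m\rceil$, with $\theta$ from Lemma~\ref{l:univalent}.

\smallskip\noindent\emph{Step 1: from phase space to parameter space.}
Let $S\subset E$ be a set of parameters for which $m$ is good. Let $X_s$, $s\in S$, be Borel subsets of $\CC$ such that $\xi_m(t)\in X_s$ whenever $s,t\in S$ and $|s-t|\le e^{-\kappa m}$. We claim that
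\begin{equation}\label{e:transfer}
\Leb(S)\le C\sup_{s\in S}|X_s| .
\end{equation}

Cover $\CC$ by finitely many balls $B_l=B(x_l,\delta/4)$. If $t\in S$ and $\xi_m(t)\in B_l$, then the branch $\psi$ associated with $t$ is defined on $B(x_l,\delta/2)$. For fixed $l$, two such branches either coincide or have disjoint images. For each of them choose $s$ in $S\cap\psi(B_l)$. Then $S\cap\psi(B_l)\subset\psi(X_s\cap B_l)$, and by Koebe's theorem this set has measure at most $C|X_s|\Leb(\psi(B_l))$. Summing over the branches and over $l$ proves~\eqref{e:transfer}.

\smallskip\noindent\emph{Step 2: good times have logarithmic gaps.}
Let $S_m$ be the set of $t$ in $E$ such that $m$ is good and $\xi_m(t)$ has no $2\delta$-univalent time in $[j_0,L(m)]$ for $f_t$. Let $X_s$ be the set of points with no $4\delta$-univalent time in $[j_0,L(m)]$ for $f_s$, so that $|X_s|\le Cm^{-2}$.

Suppose that $|s-t|\le e^{-\kappa m}$ and that $j\le L(m)$ is a $4\delta$-univalent time of $z$ for $f_s$, with branch $\phi$. Then $f_t^j\circ\phi$ is within $M^{L(m)}e^{-\kappa m}$ of the identity. For large $m$, Lemma~\ref{l:rouche} shows that $j$ is a $2\delta$-univalent time of $z$ for $f_t$. So~\eqref{e:transfer} applies and gives $\Leb(S_m)\le Cm^{-2}$. By the Borel-Cantelli lemma, almost every $t$ in $E$ belongs to only finitely many $S_m$.

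Fix such a $t$ and a large good time $m$, with branch $\psi$. The point $\xi_m(t)$ has a $2\delta$-univalent time $j$ in $[j_0,L(m)]$. Let $\phi$ be the corresponding branch, defined on $B(x,2\delta)$ with $x=\xi_{m+j}(t)$. Its image $W$ has diameter at most $\mu^{-j}\le\delta/2$. The map $g:=\xi_{m+j}\circ\psi\circ\phi$ fixes $x$ and satisfies
$$g(w)=f^j_{t'}(\phi(w)),\qquad\text{where } t'=\psi(\phi(w)).$$
Since $|t'-t|\le e^{-\kappa m}$, it is within $M^{L(m)}e^{-\kappa m}$ of the identity. By Lemma~\ref{l:rouche}, $\psi\circ\phi\circ g^{-1}$ is an inverse branch of $\xi_{m+j}$ on $B(x,\delta)$ that sends $x$ to $t$. Its image lies in $\psi(W)$. By Cauchy's estimates and the choice of $j_0$,
$$\diam\psi(W)\le C_\delta\,\mu^{-j}e^{-\kappa m}\le e^{-\kappa(m+j)},\qquad|D\phi(x)|\le C_\delta\,\mu^{-j}\le1 ,$$
where $C_\delta$ depends only on $\delta$. Thus $m+j$ is good.

It follows that almost every $t$ in $E$ has good times $m_1<m_2<\cdots$ with
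\begin{equation}\label{e:gaps}
m_{i+1}-m_i\le L(m_i),\qquad|Df_t^{m_{i+1}-m_i}(\xi_{m_i}(t))|\ge1 .
\end{equation}
In particular, for all large $n$ there is a good time in $[n,n+L(n)]$. Since $|Df_t|\le M$, it also follows that $|Df_t(\xi_n(t))|\ge M^{-L(n)}$ for all large $n$. As $|Df_t(z)|\le C\dist(z,\Crit(f_t))$, this proves~(a), with an exponent $b$ that depends only on $E$.

\smallskip\noindent\emph{Step 3: Birkhoff averages.}
Let $t\in E$, and let $\varphi:\CC\to[0,1]$ have Lipschitz constant at most $K$, with $K\ge2$. The $n$-th autocorrelation of $\varphi$ is at most $\int\varphi\,d\nu_t$ in absolute value. By Lemma~\ref{l:mixing} it is also at most $CKe^{-\theta n}$. We use the first bound for $n\le C\log K$ and the second for larger $n$. Chebyshev's inequality and the lower bound on the density of $\nu_t$ then give, for $\ell\ge1$ and $\eta>0$,
\begin{equation}\label{e:cheb}
\Big|\Big\{\Big|\frac1\ell\sum_{j<\ell}\varphi\circ f_t^j-\int\varphi\,d\nu_t\Big|\ge\eta\Big\}\Big|\le\frac{C}{\ell\eta^2}\Big(\log K\int\varphi\,d\nu_t+K^{-2}\Big).
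\end{equation}

Now let $\varphi_{i,t}$, for large $i$ and $t\in\Delta$, be real functions on $\CC$ such that, for some constant $B$,
$$|\varphi_{i,t}|\le B\log i,\qquad|\varphi_{i,t}(z)-\varphi_{i,s}(w)|\le i^B\big(\dist(z,w)+|t-s|\big).$$
Put $\ell_i:=(i+1)^3-i^3$ and, for $t$ in $E$,
$$A_{i,t}:=\frac1{\ell_i}\sum_{j<\ell_i}\varphi_{i,t}\circ f_t^j,\qquad I_{i,t}:=\int\varphi_{i,t}\,d\nu_t .$$
Fix $\eta>0$ and let $X_{i,t}:=\{|A_{i,t}-I_{i,t}|\ge\eta\}$. Rescaling $\varphi_{i,t}$ and applying~\eqref{e:cheb}, we get $|X_{i,t}|\le Ci^{-2}\log^3i$.

Let $i$ be large, and let $s,t\in E$ satisfy $|s-t|\le e^{-\kappa i^3}$. By~\eqref{e:lip}, $|A_{i,t}-A_{i,s}|\le2i^BM^{\ell_i}e^{-\kappa i^3}\le\eta$ everywhere. Evaluating at a point outside $X_{i,t}\cup X_{i,s}$ gives $|I_{i,t}-I_{i,s}|\le3\eta$. So $|A_{i,t}(z)-I_{i,t}|\ge5\eta$ implies $z\in X_{i,s}$. By~\eqref{e:transfer}, for each $m$ in $[i^3,i^3+L(i^3)]$,
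$$\Leb\big\{t\in E: m\text{ is good},\ |A_{i,t}(\xi_m(t))-I_{i,t}|\ge5\eta\big\}\le Ci^{-2}\log^3i .$$
These bounds are summable over $m$ and $i$. By Step~2, for almost every $t$ in $E$ each of these intervals eventually contains a good time. Moving the starting time from $m$ to $i^3$ changes the average by $O(i^{-2}\log^2i)$. Since $\eta$ is arbitrary, for almost every $t$ in $E$,
\begin{equation}\label{e:block}
\frac1{\ell_i}\sum_{i^3\le n<(i+1)^3}\varphi_{i,t}(\xi_n(t))-\int\varphi_{i,t}\,d\nu_t\longrightarrow0 .
\end{equation}
An incomplete block contributes only $O(i^2\log i)$ to a sum of about $i^3$ terms. So if the integrals in~\eqref{e:block} converge, the Birkhoff averages converge to the same limit.

Applying this to a countable dense set of Lipschitz functions, independent of $i$ and $t$, proves part~1 of Theorem~\ref{thm:stat}. Next, for a critical point $c'(t)$, take
$$\varphi_{i,t}(z):=\max\{\log\dist(z,c'(t)),\,-(3b+1)\log i\}.$$
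By~(a), for large $i$ the truncation does not affect the terms in~\eqref{e:block}. The Lyapunov exponent of $\nu_t$ is positive by Lemma~\ref{l:tce}, so $\log\dist(\cdot,c'(t))$ is $\nu_t$-integrable. The orbit of $c(t)$ never returns to the critical set, because $f_t\in\sT$. Hence the Birkhoff averages of $\log\dist(\cdot,c'(t))$ along $\xi_n(t)$, $n\ge1$, converge to its integral.

By part~1, the same is true for the sum of a continuous function and a linear combination of these logarithms. The function $\log|Df_t|$ is of this form, which proves part~2. So is
$$\Phi_\eps:=\sum_{c'}2\log^+\big(\sqrt\eps/\dist(\cdot,c'(t))\big),\qquad0<\eps<1 .$$
This function is non-negative, and it is at least $-\log\dist(\cdot,\Crit(f_t))$ on the $\eps$-neighborhood of the critical set. Its integral tends to $0$ with $\eps$. This proves part~3, and hence~(b).

\smallskip\noindent\emph{Step 4: the recurrence exponent.}
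By a further countable decomposition, we may assume that there is $K$ such that $\dist(f_t^n(c'),\Crit(f_t))\ge K^{-1}n^{-K}$ for all $t$ in $E$, all critical points $c'$ and all $n\ge1$.

Let $\beta>1/2$, and put $\varrho:=K^{-1}L(m)^{-K}$. For $s$ in $E$ and $j\le L(m)$, the ball $B(c'(s),\varrho)$ contains no critical value of $f_s^j$. So its pull-backs by $f_s^j$ are univalent and pairwise disjoint. By Koebe's theorem, for large $m$ the set
$$X_s:=\bigcup_{c'}\ \bigcup_{0\le j\le L(m)}f_s^{-j}\big(B(c'(s),2m^{-\beta})\big)$$
has area at most $Cm^{-2\beta}L(m)^{2K+1}$. Consider the $t$ in $E$ for which $m$ is good and $\xi_{m+j}(t)$ is within $m^{-\beta}$ of $\Crit(f_t)$ for some $j\le L(m)$. By~\eqref{e:lip} and~\eqref{e:transfer}, their measure satisfies the same bound, which is summable in $m$. By~\eqref{e:gaps}, for almost every $t$ in $E$ we conclude that $\dist(\xi_n(t),\Crit(f_t))\ge n^{-\beta}$ for all large $n$.

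Now let $0<\beta<1/2$, fix a critical point $c'$, and choose $\beta'$ in $(2\beta,1)$. Put $\ell:=\lfloor m^{\beta'}\rfloor$. Let $\varphi_s:\CC\to[0,1]$ equal $1$ on $B(c'(s),m^{-\beta}/2)$, vanish outside $B(c'(s),m^{-\beta})$, and have Lipschitz constant at most $2m^\beta$. Then $\int\varphi_s\,d\nu_s\ge C^{-1}m^{-2\beta}$. Let $X_s$ be the set of points $z$ such that $f_s^j(z)\notin B(c'(s),m^{-\beta})$ for all $j<\ell$. Applying~\eqref{e:cheb} with $\eta=\int\varphi_s\,d\nu_s$ gives
$$|X_s|\le Cm^{2\beta-\beta'}\log m .$$
Since $M^\ell e^{-\kappa m}$ is exponentially small, \eqref{e:transfer} gives the same bound for the measure of the $t$ in $E$ such that $m$ is good and $\xi_{m+j}(t)\notin B(c'(t),2m^{-\beta})$ for all $j<\ell$. This bound is summable over the $m$ in $\bigcup_i[2^i,2^i+L(2^i)]$, and for almost every $t$ in $E$ that set contains infinitely many good times. So for almost every $t$ in $E$ we have $\dist(\xi_n(t),c'(t))\le4n^{-\beta}$ for infinitely many $n$.

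Letting $\beta\to1/2$ from both sides proves~(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
Cover $\Lambda_*$ by countably many polydisc charts, near whose closures the critical points are holomorphic functions with constant multiplicities. Fix a chart and a critical point $c(\la)$. Through each $\la$ there is one coordinate disc in each direction. Say that $m$ is \emph{$n$-good} for $\la$ if it is a $(1/n,1/n)$-good time in at least one of these discs. Let $X_{n,m_0}$ be the Borel set of parameters with no $n$-good time $m\ge m_0$. Almost every parameter is a density point of each set $X_{n,m_0}$ that contains it.

Let $\la_0\in\Lambda_*$ be such a parameter, and suppose that $f_{\la_0}$ satisfies TCE and $J(f_{\la_0})=\CC$. Then $f_{\la_0}$ has no periodic critical point, so it belongs to $\sT$. The limit map in Proposition~\ref{p:scale} has a non-zero partial derivative at some point of the unit ball. Hence there are a ball $B'$ about that point and $\delta>0$ with the following property. For large $i$ and every $u$ in $B'$, the $i$-th rescaled map, restricted to the line through $u$ in that direction, has an inverse branch on the ball of radius $\delta$ about its value at $u$. This branch passes through $u$ and takes its values in the unit ball.

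In the original coordinates, the image of this branch has diameter at most $2r_i$, and $2r_i\le e^{-m_i/(2A')}$ for large $i$. So there is $n$ such that, for large $i$, the time $m_i$ is $n$-good for every parameter in $\la_0+r_iB'$. Since $m_i\to\infty$, the point $\la_0$ is not a density point of any $X_{n,m_0}$, and therefore belongs to none of them. Thus $\la_0$ has infinitely many $(1/n,1/n)$-good times in one of its coordinate discs.

The hypotheses and conclusions of Proposition~\ref{p:typical} define Borel sets of parameters. For part~1 of the theorem, note that it says exactly that the empirical measures converge to an absolutely continuous measure. When it holds, this limit is a Borel function of the parameter. So we may apply Proposition~\ref{p:typical} in each coordinate direction and use Fubini's theorem. We conclude that (a)--(c) hold, at every critical point, for almost every map as in the theorem. Since (a) holds at every critical point and the map is in $\sT$, it satisfies the polynomial recurrence condition. Now (b) and~(c) give the theorem.
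\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The family $\Rat_d$ is full. By Theorem~\ref{thm:fatou}, almost every TCE map is hyperbolic or has $J(f)=\CC$. In the first case $\Crit'(f)$ is empty and there is nothing to prove. In the second case, for almost every map no critical orbit returns to the critical set, and parts~2 and~4 of Theorem~\ref{thm:stat} give the two assertions. The same proof applies in every full family.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
If some rational map conjugate to $f$ satisfies CE, then it satisfies TCE, and so does $f$. If $f$ satisfies TCE and is not in the null set excluded by Theorem~\ref{thm:main}, then it satisfies CE and the polynomial recurrence condition. By Li's theorem~\cite[Theorem~A.1]{Li17}, see also~\cite[\S4]{Byl22}, the conjunction of these two conditions is invariant under topological conjugacy of rational maps. So every rational map conjugate to $f$ satisfies CE. The remaining implications are trivial.
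\end{proof}

\end{document}
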